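\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{hyp}[theo]{Hypothesis}
\newtheorem{de}[theo]{Definition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ta}{\mathtt a}
\newcommand{\tp}{\mathtt p}
\newcommand{\tA}{\mathtt A}
\newcommand{\sm}{\mathsf m}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sx}{\mathsf x}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\vt}{\vartheta}
\newcommand{\re}{{\rm Re}\,}
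\newcommand{\im}{{\rm Im}\,}
\newcommand{\av}{{\rm Av}\,}

\begin{document}
\title{\bf Maximal invariant tori for quasi-linear NLS on the circle without external parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of Kolmogorov's theorem for a class of quasi-linear Hamiltonian Schr\"odinger equations on the circle. Under a twist condition on the cubic terms, and with no external parameter, most of the small linear tori on which every Fourier mode has amplitude of order $\e\exp(-\log^3|k|)$ persist. They carry global, smooth, almost periodic solutions. We conjugate the equation to a semilinear one and run a KAM scheme on shrinking domains. The frequency map is not a small perturbation of its cubic approximation, and we prove its non-degeneracy by weakly nonlinear geometric optics.
\end{abstract}

\tableofcontents

\section{Introduction}

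\subsection{Main results}

This paper concerns the behaviour for all times of small solutions of
\begin{equation}\label{NLS}
\ii u_t+a(|u|^2)u_{xx}+b(|u|^2)\bar u\,u_x^2+c(|u|^2)u=0,\qquad x\in\TT:=\RR/2\pi\ZZ,
\end{equation}
where $a,b,c$ are real valued and analytic near $0$, with $a(0)=1$ and $c(0)=0$. The equation is Hamiltonian. Indeed, if $\sigma(\rho):=a(\rho)^{-1}\exp\int_0^\rho b/a$ and $G'=\sigma c$, it reads
\[
\ii\,\sigma(|u|^2)u_t=\nabla_{\bar u}\int_\TT (a\sigma)(|u|^2)|u_x|^2-G(|u|^2)\,dx,
\]
so it preserves the symplectic form $\Omega(\psi,\psi'):=\im\int_\TT\sigma(|u|^2)\bar\psi\psi'dx$. The linear equation leaves invariant each torus $\{|u_k|^2=I_k,\ k\in\ZZ\}$. We ask whether most of the tori with all the $I_k$ positive survive, as they do in finite dimension.

Local well-posedness for quasi-linear Hamiltonian NLS on $\TT$ was proved by Baldi, Haus and Montalto \cite{BHM} for small data and by Feola and Iandoli \cite{FI} for large data. The latter paper names long time stability as the next goal. In \cite{FI2}, using a convolution potential as a parameter and the method of \cite{BD}, the same authors reached times $\e^{-N}$ for reversible, parity preserving equations. For infinite times, KAM theory gives finite dimensional tori for autonomous quasi-linear equations \cite{BBM,FP}. Almost periodic response solutions of a forced quasi-linear Airy equation are constructed in \cite{CMP}.

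More is known for semilinear NLS. With a convolution potential, Bourgain \cite{Bou} constructed \emph{maximal} tori, on which each $|u_k|$ stays comparable to a prescribed amplitude; see also \cite{BMP,Cong}, and \cite{BCGP} for measure estimates. Without external parameters, finite dimensional tori go back to Kuksin and P\"oschel \cite{KP}, and typical solutions are stable for long finite times \cite{BFG}. Bernier, Gr\'ebert and Robert \cite{BGR} found infinite dimensional tori on sparse sets of modes; see \cite{WY,Hu} for equations of mKdV and Benjamin--Ono type. The work closest to ours is that of Bernier and Procesi \cite{BP}. Their tori involve all the modes of the semilinear NLS, but the actions decay superexponentially and the tori are not claimed to be maximal or typical.

As far as we know, no full dimensional KAM tori have been constructed for autonomous quasi-linear equations, with or without parameters. We construct maximal ones, for most values of the actions, under the following assumption.

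\begin{hyp}[{\bf Twist}]\label{twist}
One has $a'(0)+b(0)\neq0$, and
\[
D_k:=\big(a'(0)+b(0)\big)k^2-c'(0)\neq0\qquad\text{for all }k\in\ZZ .
\]
\end{hyp}

For $\e>0$ we set
\begin{equation}\label{cube}
L_k:=\log^3(e+|k|),\qquad \ta_k:=\e e^{-L_k},\qquad \mathcal Q_\e:=\prod_{k\in\ZZ}[\ta_k^2,2\ta_k^2],
\end{equation}
and we denote by $\mathbb P$ the product of the normalized Lebesgue measures on $\mathcal Q_\e$. The torus $\TT^\ZZ$ carries the product topology.

\begin{theo}[{\bf Maximal tori}]\label{main}
Assume Hypothesis \ref{twist}. There is a continuous injective map $\Upsilon(w)=w+O(w^3)$, from a neighbourhood of $0$ in $C^\infty(\TT)$ to $C^\infty(\TT)$, such that the following holds for all small $\e$. There is a Borel set $\mathcal G_\e\subset\mathcal Q_\e$ with
\[
\mathbb P(\mathcal G_\e)\geq1-\e^{\mathtt c},\qquad \mathtt c:=10^{-5},
\]
and for each $I\in\mathcal G_\e$ there are $\omega\in\RR^\ZZ$ and a continuous injective map $W:\TT^\ZZ\to C^\infty(\TT)$ with these properties.
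\begin{itemize}
\item[$(i)$] For every $\theta\in\TT^\ZZ$, the function $u(t)=\Upsilon(W(\theta-\omega t))$ is a global solution of \eqref{NLS}.
\item[$(ii)$] The Fourier coefficients of $W$ satisfy $\big||W_k(\theta)|-\sqrt{I_k}\big|\leq\e^{1/30}\sqrt{I_k}$ for all $k$ and $\theta$.
\item[$(iii)$] One has $\ell\cdot\omega\neq0$ for every finitely supported $\ell\in\ZZ^\ZZ\setminus\{0\}$ with $\sum\ell_k=\sum k\ell_k=0$.
\end{itemize}
These solutions are almost periodic in every Sobolev space and are not quasi-periodic.
\end{theo}

The map $\Upsilon$ is built in Section \ref{sec:semi} and does not depend on $\e$ or $I$. It contains a change of the space variable, which spreads the $k$-th mode over about $\e^2|k|$ sites. This is why $(ii)$ is stated for $W$.

Hypothesis \ref{twist} holds on an open and dense set of cubic terms. Two examples are
\[
\ii u_t+(1+|u|^2)u_{xx}+\bar uu_x^2\pm|u|^2u=0,\qquad \ii u_t+(1+|u|^2)u_{xx}-|u|^2u=0 .
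\]
The theorem also applies to the canonical Hamiltonian equations of \cite{FI} with energy
\[
\int_\TT\big(1+\kappa_1(|u|^2)\big)|u_x|^2+\kappa_2(|u|^2)(\del_x|u|^2)^2-G(|u|^2)\,dx,\qquad \kappa_1(0)=G'(0)=0,
\]
where $\kappa_1,\kappa_2,G$ are analytic. Define $h$ by $h(0)=0$ and $1+2\rho h'=(1+4\rho\kappa_2/(1+\kappa_1))^{1/2}$. The substitution $u\mapsto ue^{h(|u|^2)}$ makes the kinetic term conformal and gives \eqref{NLS} with $D_k=2\kappa_1'(0)k^2-G''(0)$.

The result has three limitations. The Galilean invariant models, which have $\kappa_1=0$, violate Hypothesis \ref{twist}. Energies which are not quadratic in $u_x$ are not treated. Finally, ``most'' refers to the law of the actions, which we do not compare with Gaussian laws on the initial datum.

\subsection{Functional setting and ideas of the proof}

We write $\jap k:=1+|k|$, $\fint$ for the mean over $\TT$, and $\del^{-1}f$ for the primitive with zero mean of $f-\fint f$. We treat $v^+=v$ and $v^-=\bar v$ as independent complex unknowns, and $H^s$ also denotes the space of such pairs. Thus $\bar f$, $\re f$, $\im f$ stand for the analytic extensions of these quantities from the real subspace.

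A finitely supported $\ell\in\ZZ^\ZZ$ has $|\ell_k|$ \emph{legs} at the site $k$, and $|\ell|:=\sum|\ell_k|$. It is \emph{admissible} if $\sum\ell_k=\sum k\ell_k=0$. We set $q(\ell):=\sum k^2\ell_k$. The identity
\begin{equation}\label{three}
j^2+m^2-(j+m-p)^2=p^2-2(j-p)(m-p)
\end{equation}
shows that
\begin{equation}\label{four}
q(\ell)\neq0\qquad\text{if $\ell$ is admissible and }0<|\ell|\leq4 .
\end{equation}
A function has \emph{momentum} $p$ if translating its argument by $y$ multiplies it by $e^{\ii py}$.

\emph{First step: a semilinear equation.} In Section \ref{sec:semi} we change the space variable, the time and the unknown, and obtain an equation with an analytic nonlinearity which gains one derivative. This is an exact, nonlinear version of the reduction to constant coefficients of \cite{FI}. It includes a gauge transformation as in \cite{HO}.

\emph{Second step: the iteration.} In Section \ref{sec:kam} we run a scheme of Arnold's type \cite{Arn}, with site dependent widths of analyticity as in \cite{Pos,Bou}; logarithmic weights were used in \cite{Cong}. At scale $r$, the modes of amplitude below $r$ range in a ball of radius $r$. Monomials with at least five such factors become small when the ball shrinks. Each of the others is non-resonant by \eqref{four}, or contains a mode whose action varies in a long enough interval.

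\emph{Third step: transversality.} It remains to show that the actions move every divisor $\ell\cdot\omega$, and this is the main point. The corrections to the cubic approximation $\del\omega_j/\del I_k=-D_k\delta_{jk}$ have size $\e^2k^2$ for all $j$ comparable to $k$. On modes of size $K\gg\e^{-2}$ they are therefore not small as an operator, and diagonal dominance, as used in \cite{BGR}, is not available. In Section \ref{sec:optics} we compute the interaction of two short waves by geometric optics (see \cite{JMR} for the general method). Its large part is a Laurent polynomial in $k$, and the rest is controlled by the discrete Hilbert transform, which also appears in \cite{BP}. In Section \ref{sec:trans} we identify this interaction with the derivative of the KAM frequencies, and vary the actions in a direction which annihilates Laurent polynomials. Since $\ell$ has finite support, a three annulus argument in the spirit of \cite{Sim} gives a scale at which such a direction detects $\ell$.

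\section{Reduction to a semilinear equation}\label{sec:semi}

\begin{de}[{\bf Regular maps}]
Let $\mathcal U$ be a small ball around $0$ in $H^2$. We write $f=O_m$ if, for every large $s$, the map $f$ is analytic from $\mathcal U\cap H^s$ to $H^{s-m}$ with norm bounded by a polynomial in $\|v\|_{H^s}$. We call $f$ \emph{regular} if $f=O_m$ for some $m$. Scalar functionals are regarded as constant functions.
\end{de}

One has $O_mO_{m'}=O_{\max(m,m')}$ and $\del^{\pm1}O_m=O_{m\pm1}$, and the mean of a regular map is $O_m$ for every $m$. If $Z=O_{m'}$ with $m'\geq0$ and $f=O_m$, then $\del_Zf:=df[Z]=O_{m+m'}$. This follows from Cauchy's inequality, after an arbitrarily small shrinking of $\mathcal U$.

\subsection{Change of the independent variables}

For a function $v(y)$ let $\rho:=|v|^2$ and $\sm:=\im(\bar vv_y)$. The functions
\[
\mu:=\tfrac12\log a,\qquad B:=b/a,\qquad Q:=\mu'B-\mu''-\mu'^2,
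\]
as well as $c$ and $\sigma$, are evaluated at $\rho$. We define
\begin{equation}\label{defs}
\begin{aligned}
&E:=\fint e^\mu,\qquad x(y):=y+\del^{-1}(e^\mu/E),\qquad \beta:=-2\del^{-1}(Q\rho_y\sm)+2\fint(B+\mu')\sm,\\
&g:=\ii\big(B\bar vv_y^2-2\mu'v|v_y|^2+E^{-2}cv\big),\qquad \tilde\alpha:=g_{\bar v_y}=-2\ii\mu'vv_y,\\
&\alpha:=g_{v_y}+\beta=\beta-2(B+\mu')\sm+\ii(B-\mu')\rho_y,\\
&\alpha_*:=g_v+2\ii Q\bar v^2v_y^2+\tfrac\ii4\alpha^2-\tfrac\ii2|\tilde\alpha|^2,\qquad M:=-\fint\im\alpha_* ,
\end{aligned}
\end{equation}
where the partial derivatives of $g$ are taken at fixed $E$. With $\beta_1:=\beta-2\mu'\sm$, consider the system
\begin{equation}\label{X}
v_\tau=X(v):=\ii v_{yy}+g+\beta v_y+\ii Mv,\qquad \xi_\tau=\mathsf f(v):=\Big(E^{-2},\fint\beta_1x_y,M\Big)\in\RR^3 .
\end{equation}

\begin{lemma}\label{hodo}
Let $\Xi(v):=v\circ x^{-1}$. If $(v,\xi)$ is a smooth solution of \eqref{X} with $v$ small, then
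\[
u(\xi_1(\tau),\cdot):=e^{-\ii\xi_3(\tau)}\,\Xi(v(\tau))(\cdot-\xi_2(\tau))
\]
solves \eqref{NLS}. The map $\Xi$ is injective, is continuous in $C^\infty$, and commutes with translations and phase rotations.
\end{lemma}

\begin{proof}
From \eqref{X} we get
\begin{equation}\label{rho}
\rho_\tau=-2\sm_y-2B\rho_y\sm+\beta\rho_y,\qquad (e^\mu)_\tau-(\beta_1e^\mu)_y=-2e^\mu\fint Q\rho_y\sm .
\end{equation}
Hence $E_\tau/E=-2\fint Q\rho_y\sm$ and $(x_y)_\tau=(\beta_1x_y)_y$, so that $(\xi_2+x)_\tau=\beta_1x_y$. Differentiate the identity $e^{\ii\xi_3}u(\xi_1,\xi_2+x(y))=v$ in $\tau$. This gives
\[
E^{-2}e^{\ii\xi_3}u_t=X-\ii Mv-\beta_1v_y=\ii\big(v_{yy}-\mu_yv_y+B\bar vv_y^2+E^{-2}cv\big),
\]
which is \eqref{NLS} because $\del_x=Ee^{-\mu}\del_y$. The function $u=\Xi(v)$ determines the diffeomorphism $x$, since $dy/dx$ is proportional to $a(|u|^2)^{-1/2}$ and $\fint(x-y)dy=0$. The other claims are clear.
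\end{proof}

\subsection{Elimination of the terms of order one and zero}

Since $\re\alpha$ has zero mean, the map
\begin{equation}\label{phi}
\phi:=\tfrac12\log(\sigma x_y)-\tfrac\ii2\del^{-1}\re\alpha=O_0\qquad\text{satisfies}\qquad2\ii\phi_y=\alpha .
\end{equation}

\begin{prop}[{\bf Semilinearization}]\label{semi}
There are $s_0\geq2$ and a map $\Phi=O_0$ with $\Phi(v)=v+O(v^3)$, which is an analytic diffeomorphism near $0$ in $H^s$ for each $s\geq s_0$, such that $w=\Phi(v)$ turns \eqref{X} into
\begin{equation}\label{weq}
w_\tau=\ii w_{yy}+\mathsf F(w),\qquad\xi_\tau=\mathsf f(\Phi^{-1}(w)).
\end{equation}
On a ball of $H^{s_0}$, the map $\mathsf F$ is analytic with values in $H^{s_0+1}$, the functional $\mathsf f\circ\Phi^{-1}$ is analytic, and $\Phi^{-1}$ preserves smoothness and is continuous in $C^\infty$. The system \eqref{weq} commutes with translations and phase rotations, and it is reversible under $w\mapsto\overline{w(-\cdot)}$, $\xi\mapsto-\xi$. In both \eqref{X} and \eqref{weq}, the coefficient of $|w_k|^2w_j$ in the $j$-th equation is $\ii D_k\delta_{jk}$.
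\end{prop}

\begin{proof}
Let $p:=\del_y^6v$. Up to a constant, $\beta_y$ equals $2\re(\ii Q\bar v^2v_y^2)$. So Leibniz' rule gives
\[
\del_Xp=\ii p_{yy}+\alpha p_y+\tilde\alpha\bar p_y+(6\alpha_y+g_v+2\ii Q\bar v^2v_y^2+\ii M)p+\alpha_1\bar p+O_5,\qquad\alpha_1=O_2 .
\]
By \eqref{phi}, the function $p_1:=e^\phi p$ satisfies
\[
(\del_X-\ii\del_y^2)p_1=\alpha_2\del_y\bar p_1+\alpha_3p_1+\alpha_4\bar p_1+O_5,
\]
with $\alpha_2=e^{\phi-\bar\phi}\tilde\alpha$, $\alpha_4=O_2$ and $\alpha_3=\del_X\phi+\frac{11}2\alpha_y+\alpha_*+\frac\ii2|\tilde\alpha|^2+\ii M$. Put
\[
p_2:=p_1+\gamma_1\del^{-1}\bar p_1+\gamma_2\del^{-1}p_1+\gamma_3\del^{-2}\bar p_1,\qquad\gamma_i=O_2 .
\]
Modulo $O_5$, the function $(\del_X-\ii\del_y^2)p_2$ equals
\[
(\alpha_2-2\ii\gamma_1)\del_y\bar p_1+(\alpha_3+\gamma_1\bar\alpha_2-2\ii\del_y\gamma_2)p_1+(\alpha_4+\gamma_2\alpha_2-2\ii\del_y\gamma_1-2\ii\gamma_3)\bar p_1 .
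\]
We choose $\gamma_1,\gamma_2,\gamma_3$ in this order so that the three brackets vanish, with $\fint\gamma_2=0$. This is possible provided that $\fint(\del_X\phi+\alpha_*+\ii M)=0$. The imaginary part vanishes by the definition of $M$, because $\fint\im\phi=0$. For the real part, \eqref{defs} and \eqref{rho} give
\[
\begin{aligned}
\re\alpha_*&=(B^2-\mu'^2-B'-2Q)\rho_y\sm-\tfrac12\beta(B-\mu')\rho_y,\\
\fint\del_X\re\phi&=\fint\Big[(B'-\mu''-B^2+B\mu'+Q)\rho_y\sm+\tfrac12\beta(B-\mu')\rho_y\Big],
\end{aligned}
\]
and the two means cancel by the definition of $Q$.

Set $\Phi(v):=\fint v+\del^{-6}p_2$. Then $(\del_X-\ii\del_y^2)\Phi=O_{-1}$. Since $\phi$ and the $\gamma_i$ are at least quadratic, $\Phi(v)=v+O(v^3)$ and the inverse function theorem applies. The relation $\del_y^6v=e^{-\phi}(\del_y^6w+O_5)$ gives the smoothness and continuity of $\Phi^{-1}$ by induction on the Sobolev index. All the formulas respect the three symmetries.

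The cubic part of $X$ is
\[
\ii b(0)\bar vv_y^2-\ii a'(0)v|v_y|^2+\ii c'(0)|v|^2v+\big(2b(0)+a'(0)\big)v_y\fint\sm+\ii v\fint\big(a'(0)|v_y|^2-2c'(0)|v|^2\big).
\]
One reads from it that the coefficient of $|v_k|^2v_j$ is $\ii D_k\delta_{jk}$. These terms commute with the linear flow, so a change of variables $v+O(v^3)$ does not alter them.
\end{proof}

The map in Theorem \ref{main} is $\Upsilon:=\Xi\circ\Phi^{-1}$.

\section{Interaction of two short waves}\label{sec:optics}

In this section $0<\nu\leq1/4$ and $\tA\geq2$ are fixed, $K$ is large, and
\begin{equation}\label{range}
K^{1/2}\leq|k|\leq K^2,\qquad K^\nu\leq|j|\leq K^{\tA},\qquad\Delta:=j^2+jk+k^2 .
\end{equation}
A family of maps is $O(K^{-N})$ if its product with $K^N$ is regular uniformly in $j,k,K$.

\subsection{Classes of symbols}

\begin{de}[{\bf Symbols}]
A family $\sbb(n)$, $n\in\ZZ$, of regular maps is \emph{classical} if there are regular maps $\sbb^{(i)}$ such that, for every $N$, the maps $n^N(\sbb(n)-\sum_{0\leq i<N}n^{-i}\sbb^{(i)})$ are regular uniformly in $n\neq0$. It is \emph{decaying} if $\sbb^{(0)}=0$. A \emph{symbol of degree $d$} is a finite sum of terms
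\begin{equation}\label{term}
j^{d_1}k^{d_2}\Delta^{-d_3}\,\sbb(j\pm k),\qquad d_1,d_2,d_3\in\ZZ,\quad d_3\geq0,\quad d_1+d_2-2d_3\leq d,
\end{equation}
with $\sbb$ classical. The term \eqref{term} is called decaying if $\sbb$ is.
\end{de}

We consider waves $e^{\ii ny}\sbb$, where $n\in\{0,j,\pm k,j\pm k\}$ and $\sbb$ is a symbol, and we give the wave the degree of $\sbb$. The operator $\del_y$ acts on $\sbb$ as $\ii n+\del_y$, so it raises the degree by at most one and preserves decaying terms. The operator $\del^{-1}$ divides the $l$-th Fourier coefficient of $\sbb$ by $\ii(n+l)$. Expanding in powers of $l/n$ gives two rules.
\begin{itemize}
\item If $n\in\{j,\pm k\}$, then $\del^{-1}$ lowers the degree by one and the mean vanishes, up to $O(K^{-N})$ for any $N$.
\item If $n=j\pm k$ and the classical factors of $\sbb$ depend on this $n$, then $\del^{-1}$ and the mean preserve the degree and make all the terms decaying.
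\end{itemize}

Let $\mathbb A:=\mathbb C[\zeta_1,\zeta_2,\zeta_3]/(\zeta_1^2,\zeta_2^2,\zeta_3^2)$. Analytic maps act on $\mathbb A$-valued arguments by Taylor's formula. For $S\subset\{1,2,3\}$ we denote by $f_S$ the coefficient of $\zeta^S:=\prod_{i\in S}\zeta_i$ in $f$. We give $\zeta_1,\zeta_2,\zeta_3$ the momenta $j,k,-k$, and call $p_S$ the momentum of $\zeta^S$.

\subsection{The approximate invariant manifold}

We look for an embedding $\iota$ and a vector field $\cY$ in the variables $(v,\zeta)$, of the form
\begin{equation}\label{ansatz}
\begin{aligned}
\iota&=v+\sum_{S\neq\emptyset}\zeta^S\psi_S(v),\qquad\psi_S=e^{\ii p_Sy}(\sbb_S^+,\sbb_S^-),\qquad\psi_{23}=0,\\
\cY&=\del_X+\zeta_2\zeta_3\del_{Y_k}-\ii(\Lambda_j+\zeta_2\zeta_3T_{jk})\zeta_1\del_{\zeta_1}-\ii\Lambda_k(\zeta_2\del_{\zeta_2}-\zeta_3\del_{\zeta_3}).
\end{aligned}
\end{equation}
Here $Y_k(v)$ is a vector field, while $\Lambda_j(v)$ and $T_{jk}(v)$ are scalars. When $j=k$ we modify \eqref{ansatz}: we take $\psi_1=\psi_2$ and $\psi_{13}=0$, add $\zeta_1\zeta_3\del_{Y_k}$ to $\cY$, and write $2T_{kk}$ in place of $T_{kk}$. In both cases $T_{jk}$ is the frequency shift of the wave $j$ caused directly by the wave $k$.

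\begin{prop}[{\bf Geometric optics}]\label{optics}
For every $N$ there are translation equivariant symbols as in \eqref{ansatz} such that
\begin{equation}\label{inv}
\cY\iota=X(\iota)+O(K^{-N})
\end{equation}
and the following holds.
\begin{itemize}
\item[$(i)$] $\sbb_1$ and $\Lambda_j$ are Laurent polynomials in $j$ alone. The difference $\sbb_1-(e^{-\phi},0)$ has degree $-1$, and $\Lambda_j-j^2$ has degree $0$. Likewise $\sbb_2,\sbb_3,\Lambda_k,Y_k$ are Laurent polynomials in $k$ alone. They are truncations of fixed formal series, and to obtain \eqref{inv} at $\zeta_1=0$ the order of truncation can be chosen independently of $\nu$. All the $\sbb_S$ are $O(K^{C\tA})$ with an absolute exponent $C$.
\item[$(ii)$] $k^{-2}T_{jk}$ is a finite sum of terms of three types: Laurent monomials in $j,k$; terms \eqref{term} of degree $-1$ with $\sbb$ independent of $n$; decaying terms of degree $0$.
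\item[$(iii)$] $T_{jk}(0)=-D_k\delta_{jk}+O(K^{-N})$.
\end{itemize}
\end{prop}

\begin{proof}
We solve \eqref{inv} one coefficient at a time. Each equation is solved by an iteration in which every step lowers the degree of the error and gains a factor $O(K^{-\nu})$. We stop after enough steps, and the equalities below hold modulo the resulting errors. Put $\mathsf L:=\del_X-dX(v)$.

\emph{Step 1: the wave number $j$.} Suppose that $\Lambda_j-j^2$ has degree $0$. By \eqref{X} and \eqref{phi}, the operator $\mathsf L-\ii\Lambda_j$ acts on the amplitude of $e^{\ii jy}(\sbb^+,\sbb^-)$ as
\[
\big(2je^{-\phi}\del_y(e^\phi\sbb^+)-\ii j\tilde\alpha\sbb^-,\ -2\ii j^2\sbb^-\big),
\]
plus terms which raise the degree by at most $0$ in the first component and $1$ in the second. Let $F=e^{\ii jy}(F^+,F^-)$ have degrees $(d,d+1)$, and consider the equation
\begin{equation}\label{solve}
(\mathsf L-\ii\Lambda_j)\psi-\ii\mathsf t\,\psi_1=F
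\end{equation}
for a wave $\psi$ and a scalar $\mathsf t$, where $\psi_1$ is as in $(i)$. Define $\sbb^-:=\ii F^-/(2j^2)$, and solve
\[
2j\del_y(e^\phi\sbb^+)-\ii\mathsf t=e^\phi(F^++\ii j\tilde\alpha\sbb^-)
\]
by taking the mean and applying $\del^{-1}$. Then $\mathsf t$ has degree $d$, $\sbb^\pm$ have degree $d-1$, and the error in \eqref{solve} has gained a factor $1/j$. Iterating, we solve \eqref{solve} with $\mathsf t$ of degree $d$.

Now start from $\sbb_1=(e^{-\phi},0)$ and $\Lambda_j=j^2$, for which $(\mathsf L-\ii\Lambda_j)\psi_1$ has degrees $(0,1)$. The same corrections, with $\mathsf t$ added to $\Lambda_j$ at each step, yield $(\mathsf L-\ii\Lambda_j)\psi_1=0$. Let $\psi_2$ be the same wave with $k$ in place of $j$, and let $\psi_3:=(\overline{\psi_2^-},\overline{\psi_2^+})$. Then $(\mathsf L+\ii\bar\Lambda_k)\psi_3=0$.

\emph{Step 2: $\Lambda_k$ can be taken real.} By the computation in Lemma \ref{hodo}, $\Xi_*X=\mathsf f_1Z_1+\mathsf f_2Z_2+\mathsf f_3Z_3$. Here $Z_1$ is the vector field of \eqref{NLS}, $Z_2=u_x$ and $Z_3=\ii u$, and all three preserve $\Omega$. So the Lie derivative of $\Xi^*\Omega$ along $X$ is a sum of exterior products, each with a factor $d\mathsf f_i$. It vanishes on $(\psi_2,\psi_3)$, because $d\mathsf f_i[\psi_2]$ and $d\mathsf f_i[\psi_3]$ are means of waves with wave number $\pm k$.

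Explicitly, $\Xi^*\Omega(\psi,\psi')=\im\int\sigma x_y\overline{\psi^\sharp}\psi'^\sharp dy$ with $\psi^\sharp:=\psi-v_y\,dx[\psi]/x_y$. Since $\sigma x_y=e^{\phi+\bar\phi}$, the quantity $\Xi^*\Omega(\psi_2,\psi_3)$ is a constant multiple of a real series $\mathsf n_k=1+O(1/k)$. By the above, $\del_X\mathsf n_k=\ii(\Lambda_k-\bar\Lambda_k)\mathsf n_k$. Multiplying $\psi_2$ by $\mathsf n_k^{-1/2}$ therefore replaces $\Lambda_k$ by its real part. We normalize $\psi_1$ in the same way. This solves \eqref{inv} for $|S|=1$.

\emph{Step 3: quadratic terms.} For $S=23$ we set $Y_k:=d^2X[\psi_2,\psi_3]$. For $S=12$, and for $S=13$ with $j\neq k$, the equations are
\[
(\mathsf L-\ii\Lambda_j-\ii\Lambda_k)\psi_{12}=d^2X[\psi_1,\psi_2],\qquad(\mathsf L-\ii\Lambda_j+\ii\Lambda_k)\psi_{13}=d^2X[\psi_1,\psi_3].
\]
Both right-hand sides have degree $2$. On amplitudes, the first operator is ${\rm diag}(2\ii jk,-2\ii\Delta)$ plus terms which raise the degree by at most one. A Neumann series gives $\psi_{12}$ of degree $0$. With $n=j-k\neq0$, the second operator is $n$ times the sum of $-2\ii\,{\rm diag}(k,j)$ and terms which preserve the degree. Hence $\sbb_{13}$ is $1/n$ times a symbol of degree $1$, and both $\psi_{13}$ and $\del_y\psi_{13}$ have degree $1$.

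\emph{Step 4: the cubic term.} For $S=123$ and $j\neq k$ we obtain \eqref{solve} with $\psi=\psi_{123}$, $\mathsf t=T_{jk}$ and
\[
F=d^3X[\psi_1,\psi_2,\psi_3]+d^2X[\psi_{12},\psi_3]+d^2X[\psi_{13},\psi_2]-\del_{Y_k}\psi_1 .
\]
The table gives the degrees of the coefficients of the building blocks of $X(\iota)$, computed without $\psi_{123}$. A dash means that the coefficient vanishes.
\[
\begin{array}{c|cccccc}
&1,2&3&12&13&23&123\\\hline
\text{analytic function of }(v^\pm,E)&0&0&0&1&0&1\\
v_y^+&1&0&1&1&-&-\\
v_y^-&0&1&1&1&-&-\\
\beta&0&0&2&1&1&1\\
M&-&-&2&2&2&-
\end{array}
\]
For the row of $\beta$ we used that $Q\rho_y\sm$ contains $(v_y^+)^2$ and $(v_y^-)^2$ but not $v_y^+v_y^-$. For the last row we used that $M$ is the mean of a polynomial of degree two in $(v_y^\pm,\beta)$. Each term of $g$ has at most two factors $v_y^\pm$. Hence every term of $F$ has degree $2$, except $\beta_{12}(v_y^-)_3$, which has degree $3$ and occurs only in $F^-$. By Step 1, $T_{jk}$ has degree $2$.

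For $j=k$ the term with $\psi_{13}$ is absent and the last term is doubled, and the same count applies. The difference between $T_{kk}$ and the value at $j=k$ of the symbol just found is thus a decaying symbol of degree $2$, supported at $n=0$.

\emph{Step 5: the denominator $\Delta$.} It arises only through $\psi_{12}$. In the second component of $d^2X[\psi_1,\psi_2]$, the terms coming from $\bar g$ have degree $1$, because $\bar g$ does not contain $(v_y^+)^2$. The terms of degree $2$ come from $\beta$ and $M$, and they are decaying. So each term of $\psi_{12}$ with $d_3>0$ has degree $-1$ or is decaying. The map $d^2X[\cdot,\psi_3]$ raises the degree by at most $2$. Both this map and the solution of \eqref{solve} preserve decaying terms. Therefore each term of $T_{jk}$ with $d_3>0$ has degree $1$ or is decaying. Splitting each $\sbb(n)$ into $\sbb^{(0)}$ and a decaying part gives $(ii)$.

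At $v=0$ one has $X=0$, $d^2X=0$, $\sbb_1=(1,0)$ and $\Lambda_j=j^2$. The $j$-th Fourier coefficient of \eqref{solve} and the last claim of Proposition \ref{semi} then give $(iii)$.
\end{proof}

For a dyadic number $K'\geq1$, let $\|\cdot\|_{K'}$ be the $\ell^2$ norm on the block $\{K'\leq\jap j<2K'\}$. For dyadic $K$ and $\Gamma$, let $\mathcal W(K,\Gamma)$ be the union of the blocks with $K/\Gamma\leq K'\leq\Gamma K$. A sequence $\sx$ is \emph{$N$-balanced} if it is supported in $\mathcal W(K,\Gamma)$, has $\ell^2$ norm one, and satisfies $\sum\sx_kk^i=0$ for all $|i|\leq N$.

\begin{lemma}[{\bf Action on balanced sequences}]\label{kernel}
Fix $T_{jk}$ as in Proposition \ref{optics}. There are $N_1$ and $s_1$ such that, for each $\Gamma$, all large $K$ and all $N_1$-balanced $\sx$, the sequence
\[
\mathsf e_j:=\sum_k\big(T_{jk}(v)-T_{jk}(0)\big)k^{-2}\sx_k,\qquad K^\nu\leq|j|\leq K^{\tA},
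\]
satisfies $\|\mathsf e\|_{K'}\leq C_\Gamma\|v\|_{H^{s_1}}\min(K'/K,K/K')^2$ for $v$ small in $H^{s_1}$.
\end{lemma}

\begin{proof}
The coefficients are analytic in $v$, which gives the factor $\|v\|_{H^{s_1}}$. The Laurent monomials contribute nothing if $N_1$ is large. We consider the other terms.

Suppose that $K/(8\Gamma)\leq K'\leq8\Gamma K$. A term of degree $-1$ is $O(1/K)$. In a decaying term, write $\sbb(n)=\sbb^{(1)}/n+O(n^{-2})$ with $n=j\pm k$, and freeze the homogeneous factor at $j=\mp k$. The term becomes $c_k\mathbf 1_{n\neq0}/n+O(\jap n^{-2}+1/K)$ with $c_k$ bounded. Such kernels are bounded on $\ell^2$, by Hilbert's inequality and Schur's test.

In the other blocks $|j/k|\notin[1/2,2]$. Expand each $\sbb(n)$ until the remainder of the whole term is $O(\max(|j|,|k|)^{-10})$, which is harmless. We are left with finitely many homogeneous rational functions of degree at most $-1$, whose poles in $k$ lie at $0$ and on $|k|=|j|$. Expand them in Laurent series in $k$. The powers $k^i$ with $|i|\leq N_1$ are annihilated by $\sx$. For large $N_1$, the rest is $O(|j|^{-1}\min(|j/k|,|k/j|)^{N_1})$. The Cauchy--Schwarz inequality concludes the proof.
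\end{proof}

\section{Normal form}\label{sec:kam}

\subsection{Scales and norms}

Let $s:=s_0+2$ and $\tp:=2s+2\cdot10^6$. For $n\geq0$ we define
\begin{equation}\label{scales}
\begin{aligned}
&r_0:=\e^{1/2},\qquad\lambda_n:=r_n^{1/100},\qquad r_{n+1}:=\lambda_nr_n,\\
&\eta_0:=10^{-6},\qquad\delta_n:=10^{-7}(n+1)^{-3/2},\qquad\eta_{n+1}:=\eta_n-\delta_n\geq\eta_0/2,\\
&r_{n,k}:=r_n\jap k^{-s}\max\big(r_n^{1/4},\jap k^{-10^6}\big),\qquad R_{n,k}:=\max\big(r_{n,k},\ta_k^{1-\eta_n}\big).
\end{aligned}
\end{equation}
We write $r_n^{-o(1)}$ for a quantity which, for each $c>0$, is at most $r_n^{-c}$ for all $n$ once $\e$ is small. Examples are $C^n$, $1/\delta_n$, and $\jap k$ for any $k$ with $\ta_k\geq r_n^C\jap k^{-C}$. From now on $\e$ is small, so that $R_{0,k}=r_{0,k}$.

The ratio $r_{n+1,k}/r_{n,k}$ lies in $[\lambda_n^{5/4},\lambda_n]$ and does not increase with $|k|$. If $R_{n,k}>r_{n,k}$, then $\ta_k\geq r_n^2$ and so $\ta_k^{\delta_n}\geq\lambda_n$. It follows that
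\begin{equation}\label{pi}
\frac{R_{n+1,k}}{R_{n,k}}\geq\frac{r_{n+1,k}}{r_{n,k}},\qquad\pi_{n,k}:=e^{\delta_n}\frac{R_{n+1,k}}{R_{n,k}}\leq\max\big(2\lambda_n,e^{-\delta_nL_k}\big).
\end{equation}
At step $n$ we shall remove the harmonics in
\[
\cZ_n:=\Big\{\ell\neq0\text{ admissible}:\ \prod_k\pi_{n,k}^{|\ell_k|}>\lambda_n^{4.9}\Big\}.
\]
By \eqref{pi}, these satisfy $|\ell|=r_n^{-o(1)}$.

Bisect each interval $[\ta_k^2,2\ta_k^2]$ repeatedly until the pieces have length at most $\lambda_nr_{n,k}^2$. The products of the pieces are the \emph{cells of generation $n$}. They are finite in number and nested, and $\mathcal Q_\e$ is the only cell of generation $0$.

Fix a cell of generation $n$, with centre $I^*$. We use variables $z_k^+=z_k$, $z_k^-=\bar z_k$, and set $J_k:=z_k^+z_k^--I_k^*$ and $z^\ell:=\prod(z_k^{{\rm sgn}\,\ell_k})^{|\ell_k|}$. For $1/2\leq\vt\leq2$ we consider series
\[
f=\sum_{\ell,\mathsf h}f_{\ell\mathsf h}z^\ell J^{\mathsf h},\qquad\|f\|_{n,\vt}:=\sum_{\ell,\mathsf h}|f_{\ell\mathsf h}|\prod_k(\vt R_{n,k})^{|\ell_k|}(\vt^2r_{n,k}^2/4)^{\mathsf h_k}<\infty .
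\]
They form a Banach algebra, because $I_k^*+\vt^2r_{n,k}^2/4\leq\vt^2R_{n,k}^2$. The norm bounds the supremum on
\[
\cD_n(\vt):=\big\{|z_k^\pm|\leq\vt R_{n,k},\ |J_k|\leq\vt^2r_{n,k}^2/4\ \text{ for all }k\big\}.
\]
This remains true for points with coordinates in a commutative Banach algebra. Re-expanding on a smaller polydisc in $J$, with a different centre, does not increase the norm.

Vector fields act as derivations in $(z,\xi)$, and their coefficients do not depend on $\xi$. We set
\[
\|Z\|_{n,\vt}:=\|Z(\xi)\|_{n,\vt}+\sup_{k,\pm}\jap k\Big(\frac{\|Z(z_k^\pm)\|_{n,\vt}}{R_{n,k}}+\frac{4\|Z(J_k)\|_{n,\vt}}{r_{n,k}^2}\Big),
\]
and we omit $\vt$ when it equals $1$. Leibniz' rule applied to each monomial gives, for $\vt'<\vt$,
\begin{equation}\label{cauchy}
\|Z(f)\|_{n,\vt'}\leq\frac{C\|Z\|_{n,\vt'}\|f\|_{n,\vt}}{\vt-\vt'},\qquad\|[Z,Z']\|_{n,\vt'}\leq\frac{C\|Z\|_{n,\vt}\|Z'\|_{n,\vt}}{\vt-\vt'}.
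\end{equation}
So if $\mathsf s:=\|\chi\|_{n,\vt}/(\vt-\vt')$ is small, the Lie series $e^\chi f$ and $e^{{\rm ad}\chi}Z$ converge in the norm $\|\cdot\|_{n,\vt'}$. They differ from $f$ and $Z$ by at most $C\mathsf s\|f\|_{n,\vt}$ and $C\mathsf s\|Z\|_{n,\vt}$. They are the pull-backs by the time one flow of $\chi$, which maps $\cD_n(\vt')$ into $\cD_n(\vt)$.

We decompose $Z=\sum Z_\ell$, where $Z_\ell(z_k^\pm)$ and $Z_\ell(\xi)$ are functions of $J$ times $z^{\ell\pm e_k}$ and $z^\ell$ respectively, and $e_k$ is the $k$-th unit vector. We call $Z$ \emph{reversible} if it is real, only admissible $\ell$ occur, $Z(z_k^+)$ has imaginary coefficients and $Z(\xi)$ has real coefficients. Then $Z_0$ is a \emph{normal form}, that is, a field
\[
\cN(z_k^\pm)=\mp\ii\omega_kz_k^\pm,\qquad\cN(\xi)=\mathtt m,
\]
where $\omega_k$ and $\mathtt m$ are real functions of the actions $I_l=z_l^+z_l^-$. The field \eqref{weq} is reversible. We call it $X_{-1}$, and we set $r_{-1}:=r_0$ and $\delta_{-1}:=\log2$.

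\subsection{The iteration}

\begin{prop}[{\bf Iteration}]\label{iter}
For $\e$ small there are families $\cC_n$ of cells of generation $n$, with $\cC_0=\{\mathcal Q_\e\}$, and for each cell in $\cC_n$ a reversible field $X_n=\cN_n+P_n$, with the following properties.
\begin{itemize}
\item[$(a)$] $\cN_n$ is a normal form with frequencies $(\omega_n,\mathtt m_n)$, and
\[
\omega_{0,k}=k^2-D_kI_k,\qquad\cN_{n+1}=\cN_n+(P_n)_0,\qquad\|P_n\|_n\leq r_n^{9/4}.
\]
\item[$(b)$] $\cC_{n+1}$ consists of those subcells of cells of $\cC_n$ whose centre $I^*$ satisfies
\begin{equation}\label{dioph}
|\ell\cdot\omega_n(I^*)|\geq\mathsf d_n:=r_n^2\lambda_n^{1.99}\qquad\text{for all }\ell\in\cZ_n .
\end{equation}
\item[$(c)$] For $n\geq-1$, $X_{n+1}$ is the pull-back of $X_n$ by the time one flow $\varphi_n$ of a real field $\chi_n$. This field has only admissible harmonics, and $\|\chi_n\|_{n+1,e^{\delta_n}}\leq r_n^{1/5}$.
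\end{itemize}
\end{prop}

\begin{proof}
\emph{Initial step.} By analyticity, the symmetric coefficient of $w_{j_1}^\pm\cdots w_{j_d}^\pm$ in $\mathsf F_k$ is at most $C^d\jap k^{-s_0-1}\prod\jap{j_i}^{s_0}$. It vanishes unless $\sum\pm j_i=k$, and then some $|j_i|\geq|k|/d$. For this index $\jap{j_i}^{s_0}r_{0,j_i}\leq d^C\jap k^{s_0}r_{0,k}$. The sum over each of the other indices costs $Cr_0$. So the part of degree $d$ of $\mathsf F$ has norm at most $(Cr_0)^{d-1}$. Similarly, the part of degree $d$ of $\mathsf f\circ\Phi^{-1}$ has norm at most $(Cr_0)^d$. Its quadratic part depends only on the actions, by the symmetries.

Let $\mathsf F^{(3)}$ be the cubic part of $\mathsf F$. By \eqref{four} we can set $\chi_{-1}:=\sum_{\ell\neq0}\ii\mathsf F^{(3)}_\ell/q(\ell)$, which has norm $O(r_0^2)$. It removes the cubic terms with $\ell\neq0$. By Proposition \ref{semi} and \eqref{cauchy} we get $(a)$ for $n=0$, with $\|P_0\|_0\leq Cr_0^4$.

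\emph{Inductive step.} Write $r,\lambda,\delta,\omega,\mathtt m,\cN,P$ for the objects of index $n$. Fix a subcell satisfying \eqref{dioph}, with centre $I^*$, and let $\|\cdot\|':=\|\cdot\|_{n+1,e^\delta}$. By $(a)$,
\begin{equation}\label{incr}
\jap j\|\omega_{l+1,j}-\omega_{l,j}\|_l+\|\mathtt m_{l+1}-\mathtt m_l\|_l\leq r_l^{9/4}\qquad(l<n).
\end{equation}
The new action radii are at most $C(r_{n+1}/r_l)^2$ times those of step $l$. Summing over $l$,
\begin{equation}\label{osc}
\jap j\|\omega_j-\omega_j(I^*)\|_{n+1,2}+\|\mathtt m-\mathtt m(I^*)\|_{n+1,2}\leq Cr^2\lambda^2 .
\end{equation}
Since $|\ell|=r^{-o(1)}$ on $\cZ_n$, a Neumann series gives $\|(\ell\cdot\omega)^{-1}\|'\leq2/\mathsf d_n$ for $\ell\in\cZ_n$.

For a harmonic $Z_\ell$ one has $[Z_\ell,\cN]=\ii(\ell\cdot\omega)Z_\ell+\mathsf KZ_\ell$, where
\[
(\mathsf KZ)(z_k^\pm):=\mp\ii Z(\omega_k)z_k^\pm,\qquad(\mathsf KZ)(\xi):=Z(\mathtt m).
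\]
The operator $\mathsf K$ commutes with multiplication by functions of $J$. It satisfies $\mathsf K^2=0$, because $(\mathsf KZ)(J_k)=0$. Moreover $\|\mathsf KZ\|'\leq Cr^2\lambda^2\|Z\|'$ by \eqref{cauchy} and \eqref{osc}. Hence
\[
\chi_n:=\sum_{\ell\in\cZ_n}\Big(\frac{\ii P_\ell}{\ell\cdot\omega}-\frac{\mathsf KP_\ell}{(\ell\cdot\omega)^2}\Big)\qquad\text{solves}\qquad[\chi_n,\cN]=-\sum_{\ell\in\cZ_n}P_\ell,
\]
and $\|\chi_n\|'\leq C\|P\|'/\mathsf d_n$.

We now compare $\|\cdot\|'$ with $\|\cdot\|_n$. The radius of $z_k^\pm$ is multiplied by $\pi_{n,k}\in[\lambda^{5/4},1]$, and that of $J_k$ by at least $\lambda^{5/2}$. So the contribution of $P_\ell$ to each entry of the norm is multiplied by at most $C\lambda^{-5/2}\prod\pi_{n,k}^{|\ell_k|}$. Therefore
\[
\|P\|'\leq C\lambda^{-5/2}r^{9/4},\qquad\Big\|\sum_{\ell\notin\cZ_n\cup\{0\}}P_\ell\Big\|'\leq C\lambda^{2.4}r^{9/4}.
\]
As $r^{1/4}=\lambda^{25}$, the first bound gives $\|\chi_n\|'\leq C\lambda^{20.51}\leq r^{1/5}$.

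In the Lie series for $e^{{\rm ad}\chi_n}X_n$, the unbounded field $\cN$ enters the brackets only through the bounded field $[\chi_n,\cN]$. We obtain $X_{n+1}=\cN+(P)_0+P_{n+1}$ with
\[
\|P_{n+1}\|_{n+1}\leq C\lambda^{2.4}r^{9/4}+C\delta^{-1}\lambda^{17.5}r^{9/4}\leq(\lambda r)^{9/4}.
\]
Finally, $\chi_n(z_k^+)$ has real coefficients and $\chi_n(\xi)$ has imaginary ones, so $X_{n+1}$ is reversible.
\end{proof}

We set $\Psi_n:=\varphi_{-1}\circ\dots\circ\varphi_{n-1}$, and use the same names for the $z$-components of these maps. By $(c)$, $\varphi_n^{\pm1}$ moves each $z_k^\pm$ and $J_k$ by at most $r_n^{1/5}$ times its radius in $\cD_{n+1}(1)$. Also $\cD_{n+1}(\vt)\subset\cD_n(\vt)$ for $\vt\geq1/8$, and $\cD_{n+1}(e^{\delta_n})\subset\cD_n(1)$.

Cauchy's inequality and \eqref{incr} give the following bounds, for $m\leq n$ and for actions $I,I'$ with $|I_l-I_l^*|,|I_l'-I_l^*|\leq r_{n,l}^2/8$ for all $l$:
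\begin{align}
|\del_{I_k}\omega_{n,j}(I)-\del_{I_k}\omega_{m,j}(I)|&\leq Cr_m^{1/4}\jap k^{\tp}/\jap j,\label{der1}\\
|\del_{I_k}\omega_{n,j}(I)-\del_{I_k}\omega_{n,j}(I')|&\leq C\jap k^{\tp}\sup_l|I_l-I_l'|/r_{n,l}^2 .\label{der2}
\end{align}

\begin{lemma}[{\bf Modewise estimate}]\label{modewise}
Let $z\in\cD_{n+1}(1)$ satisfy $|z_l^\pm|\leq2\ta_l$ for all $l$. Then $|\chi_n(z_k^\pm)|\leq r_n^{1/10}\ta_k$ at $z$, for all $k$.
\end{lemma}

\begin{proof}
We drop the index $n+1$ from the radii. Put $\gamma_l:=2\ta_l/R_l\leq e^{-\eta_0L_l/3}$. Then $|\chi_n(z_k^\pm)|\leq r_n^{1/5}R_k\sup\prod\gamma_l^{|\ell_l|}$, where the supremum is over $\ell\neq0$ with $\sum l\ell_l=\pm k$. If $R_k>r_k$, then $R_k\leq r_{n+1}^{-2\eta_0}\ta_k$ and we are done.

Let $R_k=r_k$. Let $j$ be a leg of $\ell$ of largest modulus, and let $\Sigma$ be the sum of $L_l$ over the other legs. Then
\[
R_k\prod\gamma_l^{|\ell_l|}\leq2\ta_k\,(r_k/r_j)\,e^{L_k-L_j}e^{-\eta_0\Sigma/3},
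\]
and it suffices to bound the factor which multiplies $2\ta_k$ by a constant. If $|j|\geq|k|$, this holds because $L_l-(\tp/2)\log\jap l$ increases for large $|l|$.

If $|j|<|k|$, then $r_k\leq r_j$. Let $m$ be the sum of the moduli of the other legs. Then $|k|\leq|j|+m$, $m\leq\Sigma|j|$ and $\log(e+m)\leq C\Sigma^{1/3}$. Moreover
\[
L_k-L_j\leq3\log^2(e+|j|+m)\log\Big(1+\frac m{e+|j|}\Big).
\]
This is bounded if $|j|\geq m^2$, and is at most $C\Sigma^{2/3}\log(1+\Sigma)$ otherwise. In both cases it is at most $C+\eta_0\Sigma/3$.
\end{proof}

\section{Transversality}\label{sec:trans}

This section proves the key estimate of the paper.

\begin{theo}[{\bf Transversality}]\label{trans}
There is $C_*$ such that the following holds for $\e$ small. Let $I$ belong to a cell of $\cC_n$, and let $1\leq N\leq r_n^{-1/C_*}$. Suppose that $\ell$ has at least one leg in $\{|k|\leq N\}$ and at most four legs in $\{|k|>N\}$. Then
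\[
|\del_{I_k}(\ell\cdot\omega_n)(I)|\geq(2N)^{-C_*}\qquad\text{for some }|k|\leq C_*N .
\]
\end{theo}

We first relate $\omega_n$ to the coefficients $T_{jk}$ of Section \ref{sec:optics}. Then we choose the direction in which to vary the actions.

\subsection{The derivative of the frequency map}

\begin{prop}[{\bf Comparison}]\label{compare}
There are constants $C_0$, $\tA$, $C_1\geq8(\tp+2)$, $\nu$, $N_2$, and symbols $T_{jk}$ given by Proposition \ref{optics} with $N\geq3$, such that the following holds for each $\Gamma$ and all small $\e$. Let $I$ belong to a cell of $\cC_n$, let $r_n\leq K^{-C_1}<r_0$, and let $\sx$ be $N_2$-balanced on $\mathcal W(K,\Gamma)$. Then there is a sequence $\mathsf J$, supported in $|i|\leq8\Gamma K$ and bounded by $K^{C_0}$, such that uniformly in $j\in\ZZ$
\begin{equation}\label{comp}
d\omega_{n,j}(I)[\mathsf J]=\mathbf 1_{\{K^\nu\leq|j|\leq K^{\tA}\}}\sum_k\frac{\sx_k}{k^2}\,\av T_{jk}(v)+O(K^{-2}).
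\end{equation}
Here ${\rm Av}$ is an average, independent of $j$ and $k$, over functions $v$ with $|\Phi(v)_l|\leq2\ta_l$ for all $l$.
\end{prop}

\begin{proof}
The constants will be chosen in the order $C_0,\tA,C_1,\nu$, then the symbols, then $N_2$. The condition $K^{-C_1}<r_0$ makes $K$ large when $\e$ is small. Let $m\leq n$ be the first index with $r_m\leq K^{-C_1}$, so that $r_m\geq K^{-2C_1}$. We write $r,\omega,\cN,P$ for the objects of index $m$. We call \emph{negligible} a quantity which is $O(K^{-N})$ for every $N$. For the coordinates $z_i^\pm$ and $J_i$ we require in addition a factor $\jap i^{-s}$ and $\jap i^{-2s}$ respectively.

\emph{Step 1: base points.} For $h$ a small negative power of $K$, and $1/8\leq\vt\leq1$, let
\[
\cB(\vt):=\big\{z\in\cD_m(\vt):\ |z_l^\pm|\leq\vt^{1+h|l|}R_{m,l}\text{ for all }l\big\}.
\]
Let $\vt'<\vt$. Complex translations by $y$ with $|\im y|\leq h\log(\vt/\vt')$ map $\cB(\vt')$ into $\cB(\vt)$. So a bounded analytic function $f$ of momentum $p$ satisfies
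\begin{equation}\label{mom}
\sup_{\cB(\vt')}|f|\leq(\vt'/\vt)^{h|p|}\sup_{\cB(\vt)}|f| .
\end{equation}
In particular $|P(z_l^\pm)|\leq r^{9/4}\vt^{h|l|}R_{m,l}$ on $\cB(\vt)$. Thus the flow of $P$ maps $\cB(\vt')$ into $\cB(\vt)$ for complex times up to $c\,r^{-9/4}$. For any bounded analytic $f$ this gives
\begin{equation}\label{Pf}
\sup_{\cB(\vt')}|P(f)|\leq Cr^{9/4}\sup_{\cB(\vt)}|f| .
\end{equation}

The function $v:=\Phi^{-1}(\Psi_m(z))$ is small in $H^{s_0}$ on $\cB(1)$. By \eqref{mom}, each of its Sobolev norms is bounded on $\cB(1/2)$ by a power of $1/h$. Hence, given finitely many regular maps and $c>0$, all of them are at most $K^c$ on $\cB(1/2)$ if the exponent of $h$ is small enough. We shall always choose $h$ in this way, after the symbols.

Let $\tilde I_l:=I_l$ if $\ta_l\geq r^3\jap l^{-s}$, and $\tilde I_l:=0$ otherwise. The sites with $\tilde I_l\neq0$ have size $K^{o(1)}$. Let $\mathbf T$ be the real torus with actions $\tilde I$, and let ${\rm Av}$ be the average over it. The set $\cB(1/8)$ contains the complex extension of $\mathbf T$ to angles with imaginary parts at most $1$. By Lemma \ref{modewise}, $|\Phi(v)_l|\leq2\ta_l$ on $\mathbf T$.

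\emph{Step 2: the waves in normal form coordinates.} Let $\iota$ be given by Proposition \ref{optics}. For $z\in\cB(1/2)$ and $0\leq l\leq m$, consider the $\mathbb A$-valued points
\[
Z^{(l)}:=\Psi_l^{-1}\big(\Phi(\iota(v))\big),\qquad Z:=Z^{(m)}.
\]
The constant term of $Z^{(l)}$ is $\varphi_l\circ\dots\circ\varphi_{m-1}(z)$. It lies in $\cD_l(0.6)$, and for $l<m$ also in $\cD_{l+1}(0.6)$.

We start with a crude bound. In the norm $\sup\jap i^s|z_i^\pm|$, each $\varphi_l^{-1}$ is analytic and bounded on a ball of radius $r_{l+1}^3$ around this constant term. Since $\prod_{l\leq m}r_l\geq r^{101}$, the derivatives of $\Psi_l^{-1}\circ\Phi$ of order at most four, acting on $H^s$, are bounded by $K^{C_2}$. The exponent $C_2$ depends on $C_1$, but not on the accuracy $N$ in \eqref{inv}. Two facts follow.

First, by \eqref{mom}, on $\cB(1/4)$ any coefficient of $Z^{(l)}$, of $J(Z^{(l)})$ or of $\omega_j(Z)$ is negligible if its momentum $p$ is such that $h|p|$ exceeds a positive power of $K$. With $K_1:=4\max(|j|,|k|)$, this applies to:
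\begin{itemize}
\item the coefficients of $J_i$ and $\omega_j$ with $|S|=1$ or $3$;
\item the non-constant coefficients of $z_i^\pm$, hence also of $J_i$, for $|i|\geq K_1$.
\end{itemize}
Second, for any prescribed $N'$, a large enough $N$ in \eqref{inv} gives
\begin{equation}\label{eqZ}
\cY Z=(\cN+P)(Z)+O(K^{-N'}).
\end{equation}
In $\cY$, the derivative $\del_X$ acts on functions of the base point $z$ as $\cN+P$.

Next we prove a bound without loss in $r$. Give $\mathbb A$ the norm $\sum|f_S|\varrho_l^{|S|}$, where $\varrho_l:=20^{-l}K^{-C}r_{l,K_1}$. We claim that $Z^{(l)}\in\cD_l(0.9)$ for $z\in\cB(1/4)$. For $l=0$ this holds if $C$ is large in terms of $\tA$ only, by Proposition \ref{optics}$(i)$ and because $R_{0,i}=r_{0,i}$.

Assume the claim for $l$, and put $\mathsf r:=r_{l+1,K_1}/r_{l,K_1}$. By \eqref{pi}, for $|i|\leq K_1$ the radii of $z_i^\pm$ and $J_i$ are multiplied by at least $\mathsf r$ and $\mathsf r^2$ at the next step, whereas $\varrho_{l+1}=\mathsf r\varrho_l/20$. The linear part of $J_i$ is negligible, and so are all the non-constant terms for $|i|\geq K_1$. Thus, in the new norm, the non-constant part of each coordinate is at most one tenth of its new radius. Hence $Z^{(l)}\in\cD_{l+1}(0.8)$, and applying $\varphi_l^{-1}$ proves the claim for $l+1$. In conclusion,
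\begin{equation}\label{jets}
Z\in\cD_m(0.9)\qquad\text{with}\qquad\varrho_m\geq rK^{-C_3},
\end{equation}
where $C_3$ depends on $\tA$ but not on $C_1$. If we set $\zeta_1=0$, the same argument applies with $K_1=4|k|$, and then $C_3$ does not depend on $\tA$ either.

We also need that
\begin{equation}\label{lower}
|(Z_j^+)_1|\geq1/2\qquad\text{on }\cB(1/4).
\end{equation}
The entries of the tangent vector $(Z^{(l)})_1$ outside $|j|/2\leq|i|\leq2|j|$ are negligible, and so are its $J$-components. In this range of $i$ the radii $R_{l,i}=r_{l,i}$ are comparable to each other. By Cauchy's inequality, $d\varphi_l^{-1}$ therefore changes these entries by at most $Cr_l^{1/5}$ times their supremum, up to negligible terms. At the start, the entries of $d\Phi(v)\psi_1$ are close to those of $(e^{\ii jy},0)$, because $d\Phi(v)$ is close to the identity on $H^{s_0}$ and $\sbb_1$ is close to $(1,0)$. This proves \eqref{lower}.

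\emph{Step 3: the direction $\mathsf J$.} We define
\[
\mathsf J_i:=\sum_k\frac{\sx_k}{k^2}\,\av J_i(Z)_{23}\quad\text{for }|i|\leq8\Gamma K,\qquad\mathsf J_i:=0\quad\text{otherwise}.
\]
Note that $\sum|\sx_k|k^{-2}\leq1$. By \eqref{jets} with $\zeta_1=0$ we have $|\mathsf J_i|\leq K^{C_0}$, where $C_0$ depends on none of the later constants. The entries we omitted are negligible, and so are $J(Z)_2$ and $J(Z)_3$. Since the actions are constant on $\mathbf T$, up to a negligible error
\begin{equation}\label{dJ}
d\omega_j(\tilde I)[\mathsf J]=\sum_k\frac{\sx_k}{k^2}\,\av\omega_j(Z)_{23}.
\end{equation}
Take $\tA:=C_0+2\tp+5$. For $|j|>K^{\tA}$, formula \eqref{comp} follows from \eqref{der1} with $m=0$. For the other $j$, by \eqref{der1} and \eqref{der2}, the left-hand sides of \eqref{comp} and \eqref{dJ} differ by $O(r^{1/4}K^{\tA})$. We fix $C_1\geq8(\tp+2)$ so large that
\[
r^{1/4}\big(K^{\tA}+K^{4C_3}\big)\leq K^{-3}.
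\]
It remains to compute the right-hand side of \eqref{dJ}.

\emph{Step 4: the modes $|j|<K^\nu$.} Here we set $\zeta_1=0$, and $j$ is only the index of a coordinate. Fix the symbols so that the error in \eqref{eqZ} is at most $r^2K^{-s-3}$. Then fix $\nu$ so small that $h=K^{-\nu}$ is allowed in Step 1. By \eqref{jets}, $V:=(Z_j^+)_{23}$ is at most $R_{m,j}r^{-2}K^{2C_3}$. Take the coefficient of $\zeta_2\zeta_3$ in \eqref{eqZ} and use \eqref{Pf} and \eqref{jets}. On $\cB(1/8)$ we get
\[
\cN(V)+\ii\omega_jV+\del_{Y_k}z_j^++\ii\,\omega_j(Z)_{23}\,z_j^+=O(R_{m,j}K^{-3}).
\]
Consider the complex torus with actions $\tilde I$ on which $|z_j^+|=R_{m,j}/100$, the other modes being as on $\mathbf T$. It lies in $\cB(1/8)$. Divide by $z_j^+$ and average over this torus. The first two terms give $\cN(V/z_j^+)$, which has zero average. The average of $\omega_j(Z)_{23}$ is the same as over $\mathbf T$, by Cauchy's theorem if $\tilde I_j\neq0$ and by the mean value property if $\tilde I_j=0$. Since $Y_k$ is a Laurent polynomial in $k$,
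\begin{equation}\label{kill}
\sum_k\sx_kk^{-2}Y_k=0
\end{equation}
for $N_2$ large. Hence \eqref{dJ} is $O(K^{-3})$.

Passing to a longer truncation of $\psi_2$ and $\psi_3$ changes $\mathsf J$, and the two sides of \eqref{dJ}, by $O(K^{-3})$. This follows from the crude bound, provided that the present truncation was taken long enough. So we may define $\mathsf J$ with the symbols of the next step.

\emph{Step 5: the modes $K^\nu\leq|j|\leq K^{\tA}$.} Now that $\nu$ is known, we fix all the symbols so that \eqref{eqZ} holds with $N'$ large compared with $C_1$, $C_2$ and $C_3$. Then we fix $h\geq K^{-\nu/2}$ as in Step 1 with $c=\nu/2$, and $N_2$ so that \eqref{kill} holds. Write $Z_S:=(Z_j^+)_S$ and $\omega_S:=\omega_j(Z)_S$. Suppose first that $j\neq k$.

We show that $\omega_{12}$ and $\omega_{13}$ are $O(r^{1/4}K^{2C_3})$ on $\mathbf T$. As $\cN(\omega_j)=0$, formulas \eqref{eqZ}, \eqref{cauchy}, \eqref{Pf} and \eqref{jets} give
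\[
(\cN-\ii\Lambda_j-\ii\Lambda_k)\omega_{12}=O(r^{1/4}K^{2C_3}),\qquad(\cN-\ii\Lambda_j+\ii\Lambda_k)\omega_{13}=O(r^{1/4}K^{2C_3}).
\]
If $j=-k$, then $\omega_{13}$ is negligible by \eqref{mom}. In all the other cases $|j^2\pm k^2|\geq K^{1/2}$. On the complex extension of $\mathbf T$, the field $\cN$ is a rotation with frequencies $K^{o(1)}$, while $\Lambda_j-j^2$ and $\Lambda_k-k^2$ are $O(K^{1/8})$. We solve for the term which carries $j^2\pm k^2$ and iterate a fixed number of times, using Cauchy's inequality on shrinking strips. Each iteration gains $K^{-1/4}$, and the claim follows.

Here $R_{m,j}\leq r$, so \eqref{jets} gives $|Z_S|\leq r^{1-|S|}K^{|S|C_3}$. The coefficients of $\zeta_1$ and $\zeta_1\zeta_2\zeta_3$ in \eqref{eqZ} then read, on $\mathbf T$,
\[
\begin{aligned}
(\del_X-\ii\Lambda_j+\ii\omega_j)Z_1&=O(r^{9/4}K^{C_3}),\\
(\del_X-\ii\Lambda_j+\ii\omega_j)Z_{123}+\del_{Y_k}Z_1+\ii(\omega_{23}-T_{jk})Z_1&=O(r^{1/4}K^{3C_3}).
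\end{aligned}
\]
By \eqref{lower}, $f:=Z_{123}/Z_1$ is analytic and $O(r^{-2}K^{3C_3})$ on $\cB(1/4)$. Using \eqref{Pf} we obtain
\[
\cN(f)+\frac{\del_{Y_k}Z_1}{Z_1}+\ii(\omega_{23}-T_{jk})=O(r^{1/4}K^{4C_3})=O(K^{-3}).
\]
If $j=k$, then $Z_2=Z_1$ and $\omega_{13}=\omega_{23}$. With the modified ansatz \eqref{ansatz}, the same relation holds with $f/2$ in place of $f$.

We average over $\mathbf T$, which removes $\cN(f)$, and sum against $\sx_kk^{-2}$. As $Z_1$ does not depend on $k$, the second term disappears by \eqref{kill}. Together with \eqref{dJ} this proves \eqref{comp}.
\end{proof}

\subsection{Choice of the direction}

\begin{lemma}[{\bf Three annuli}]\label{annuli}
For every $N_0$ there is a dyadic $\Gamma\geq2$ such that the following holds for all large dyadic $K$. Let $\ell'$ be a real sequence with $\mathsf n:=\|\ell'\|_K>0$ and $\|\ell'\|_{K'}\leq\mathsf nK/K'$ for all $K'$. Then there is an $N_0$-balanced $\sx$ on $\mathcal W(K,\Gamma)$ with $\sum\ell_k'\sx_k\geq\mathsf n/(2\Gamma)$.
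\end{lemma}

\begin{proof}
Let $f(k)=\sum_{|i|\leq N_0}f_ik^i$ be the orthogonal projection of $\ell'$, in $\ell^2(\mathcal W(K,\Gamma))$, on the Laurent polynomials of this form. It suffices to show that $\|\ell'-f\|\geq\mathsf n/(2\Gamma)$ in that space, since we can then take $\sx$ proportional to $\ell'-f$.

Suppose not. Then $\|f\|_K\geq\mathsf n/2$, and $\|f\|_{K'}\leq2\mathsf nK/K'$ for $K'=\Gamma^{\pm1}K$. By Riemann sums and the equivalence of norms in finite dimension, $\|f\|_{K'}$ is comparable to $\sum|f_i|K'^{\,i+1/2}$ for large $K'$, with constants depending only on $N_0$. Hence
\[
|f_i|K^{i+1/2}\leq C\mathsf n\,\Gamma^{-|i+3/2|}\leq C\mathsf n\,\Gamma^{-1/2}.
\]
For large $\Gamma$ this contradicts $\|f\|_K\geq\mathsf n/2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{trans}}]
Take the constants and symbols of Proposition \ref{compare}, then $N_1$ from Lemma \ref{kernel}, then $\Gamma$ from Lemma \ref{annuli} with $N_0=\max(N_1,N_2)$. Among the five numbers $(4\Gamma)^iN$, $0\leq i\leq4$, there is one, $N'$, such that $\ell$ has no leg with $N'<|k|\leq4\Gamma N'$. Let $\ell'$ be the restriction of $\ell$ to $|k|\leq N'$, so that $\ell'\neq0$ and $|\ell-\ell'|\leq4$.

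Choose a dyadic $K\leq2N'$ which maximizes $K\|\ell'\|_K$, and put $\mathsf n:=\|\ell'\|_K\geq1$. Then $\ell=\ell'$ on $\mathcal W(K,\Gamma)$, and
\[
\|\ell'\|_{K'}\leq\mathsf nK/K'\quad\text{for all }K',\qquad|\ell|\leq CK\mathsf n .
\]

Suppose first that $K^{-C_1}\geq r_0$. Pick $k$ in the block of $K$ with $|\ell_k|\geq\mathsf n(2K)^{-1/2}$. By \eqref{der1} with $m=0$,
\[
|\del_{I_k}(\ell\cdot\omega_n)+D_k\ell_k|\leq Cr_0^{1/4}K^{\tp}|\ell|\leq Cr_0^{1/8}|\ell_k| .
\]
The claim follows, because $\inf|D_k|>0$ by Hypothesis \ref{twist}.

Suppose now that $K^{-C_1}<r_0$. Then $K$ is large, and $r_n\leq K^{-C_1}$ if $C_*\geq2C_1$. Take $\sx$ from Lemma \ref{annuli} and $\mathsf J$ from Proposition \ref{compare}. The functions $v$ in \eqref{comp} are $O(\e)$ in $H^{s_1}$. So the sequence $\mathsf e$ of Lemma \ref{kernel} satisfies
\[
\sum_j|\ell_j\mathsf e_j|\leq C\e+C\e\sum_{K'}\mathsf n\frac K{K'}\min\Big(\frac{K'}K,\frac K{K'}\Big)^2\leq C\e\mathsf n .
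\]
With \eqref{comp} and Proposition \ref{optics}$(iii)$ we conclude that
\[
d(\ell\cdot\omega_n)(I)[\mathsf J]=-\big(a'(0)+b(0)\big)\sum_k\ell_k\sx_k+O\big(\e\mathsf n+\mathsf n/K\big).
\]
By Hypothesis \ref{twist}, the modulus of this quantity is bounded below by a positive constant. Since $\mathsf J$ is supported in $|i|\leq8\Gamma K$ and bounded by $K^{C_0}$, one of the corresponding partial derivatives is at least $cK^{-C_0-1}$. As $K\leq CN$, the theorem follows.
\end{proof}

\section{Construction of the tori}

Let $\mathcal G_\e$ be the intersection over $n$ of the unions of the cells of $\cC_n$. We first estimate its measure.

\begin{prop}[{\bf Measure estimate}]\label{measure}
For $\e$ small, $\mathbb P(\mathcal G_\e)\geq1-\e^{\mathtt c}$.
\end{prop}

\begin{proof}
Fix a cell of $\cC_n$ and write $r,\lambda,\delta$ for $r_n,\lambda_n,\delta_n$. We call a site $k$ \emph{low} if $\pi_{n,k}>\lambda^{0.99}$, and \emph{high} otherwise.

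\emph{The low sites.} If $k$ is low, then $R_{n+1,k}>r_{n+1,k}$, and so $\ta_k^{1-\eta_0}\geq\lambda^{0.99}r_{n,k}/2$. It follows that $\jap k=r^{-o(1)}$ and $\ta_k\geq r\lambda^{0.991}$. Let $N$ be the largest value of $\jap k$ over the low sites. For $|k|\leq C_*N$, the number $L_k$ exceeds its maximum over the low sites by at most $C\log^2(e+N)=o(\log(1/r))$. Hence $\ta_k\geq r\lambda^{0.992}$ for such $k$, and the side of the cell in the direction $k$ has length at least $r^2\lambda^{1.984}$.

\emph{Counting the divisors.} Each $\ell\in\cZ_n$ has at most four high legs. Since $|\omega_{n,k}-k^2|\leq1/8$, condition \eqref{dioph} is automatic if $|q(\ell)|>|\ell|$. By \eqref{four} it is also automatic if $\ell$ has no low leg. We count the remaining $\ell$.

By \eqref{pi}, the low part of $\ell$ satisfies $\sum|\ell_k|L_k\leq5\delta^{-1}\log(1/\lambda)$. With $\mathsf u:=10^{-5}\delta$, the number of low parts is therefore at most
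\[
\lambda^{-5\cdot10^{-5}}\prod_k\coth(\mathsf uL_k/2)\leq\lambda^{-5\cdot10^{-5}}\exp\Big(\frac2{\mathsf u}\sum_ke^{-\mathsf uL_k/2}\Big).
\]
The argument of the exponential is at most $e^{C\mathsf u^{-1/2}}\leq e^{C'(n+1)^{3/4}}$. Since $\log(1/r)=1.01^n\log(1/r_0)$, there are at most $\lambda^{-0.001}$ low parts.

Let $H:=r_{n+1}^{-1/(4\cdot10^6)}$. If $\jap k\geq H$, then $\pi_{n,k}\leq2\lambda^{5/4}$. So the restriction $\ell''$ of $\ell$ to such sites has at most three legs. It satisfies $|\sum k\ell_k''|\leq|\ell|H$ and $|q(\ell'')|\leq2|\ell|H^2$. These bounds force its sites to be $O(|\ell|^2H^2)$. This is clear if the legs have the same sign. For two legs $j\neq k$ of opposite signs it follows by factoring $j^2-k^2$. For three legs of mixed signs it follows from \eqref{three}, where the factors $j-p$ and $m-p$ are non-zero integers because legs of opposite signs lie at distinct sites. Hence there are at most $H^8r^{-o(1)}\leq\lambda^{-0.001}$ high parts.

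\emph{Conclusion.} For each of these $\ell$, Theorem \ref{trans} gives $|k|\leq C_*N$ such that $|\del_{I_k}(\ell\cdot\omega_n)|\geq(2N)^{-C_*}$ at the centre of the cell. By \eqref{der2}, this derivative varies on the cell by at most $\lambda r^{-o(1)}$, so half of the lower bound holds on the whole cell. If a subcell is discarded because of $\ell$, then $|\ell\cdot\omega_n|\leq2\mathsf d_n$ on it, by \eqref{osc}. By Fubini's theorem, such subcells have relative measure at most
\[
r^{-o(1)}\mathsf d_n/(r^2\lambda^{1.984})=r^{-o(1)}\lambda^{0.006}.
\]
Summing over $\ell$, the discarded proportion of the cell is at most $\lambda_n^{0.003}$. Finally $\sum_n\lambda_n^{0.003}\leq\e^{\mathtt c}$ for $\e$ small.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Let $I\in\mathcal G_\e$, and choose nested cells of the families $\cC_n$ containing it. The torus parametrized by $z_k^\pm(\theta):=\sqrt{I_k}e^{\pm\ii\theta_k}$ lies in $\cD_n(1/2)$ for every $n$.

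\emph{The limit.} Write $\Psi_n(z,\xi)=(\Psi_n(z),\xi+\mathsf g_n(z))$. By \eqref{cauchy} and Proposition \ref{iter}$(c)$, the components of $\Psi_n(z)$ and $\mathsf g_n$ have bounded norms $\|\cdot\|_n$, and their increments are $O(r_n^{1/5}/\delta_n)$. So they converge uniformly on the torus to continuous functions $\Psi(\theta)$ and $\mathsf g(\theta)$. By Lemma \ref{modewise},
\begin{equation}\label{close}
|\Psi(\theta)_k-\sqrt{I_k}e^{\ii\theta_k}|\leq\ta_k\sum_{n\geq-1}r_n^{1/10}\leq\e^{1/30}\sqrt{I_k}.
\end{equation}
The same bound holds for each $\Psi_n$, so the convergence and the continuity hold in $C^\infty$. By \eqref{incr}, $(\omega_n(I),\mathtt m_n(I))$ converges to some $(\tilde\omega,\mathtt m)$.

Along the orbits of $\cN_n$ on the torus, $\Psi_n$ solves \eqref{weq} up to the error $P_n(\Psi_n)$, which is $O(r_n^{9/4})$ in each component. Passing to the limit in the integral form of the equation, we find that
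\[
w(\tau)=\Psi(\theta-\tilde\omega\tau),\qquad\xi(\tau)=\mathtt m\tau+\mathsf g(\theta-\tilde\omega\tau)
\]
solves \eqref{weq} for every $\theta$.

For each $n$ we have $\Psi=\Psi_n\circ\Psi^{(n)}$, where $\Psi^{(n)}$ is the limit of $\varphi_n\circ\dots\circ\varphi_l$ as $l\to\infty$. The map $\Psi_n$ is injective, and $\Psi^{(n)}(\theta)\to z(\theta)$ as $n\to\infty$ by Lemma \ref{modewise}. Hence $\Psi$ is injective.

A fixed admissible $\ell\neq0$ belongs to $\cZ_n$ for all large $n$, because $\pi_{n,k}\to1$ for each $k$. So \eqref{dioph}, \eqref{osc} and \eqref{incr} give
\begin{equation}\label{nonres}
|\ell\cdot\tilde\omega|\geq\mathsf d_n/2-2|\ell|r_n^{9/4}>0\qquad\text{for large }n .
\end{equation}

\emph{Return to the original time.} The maps $\Upsilon$ and $\Psi$ commute with translations and phase rotations. These act on the angles by $\theta_k\mapsto\theta_k+ky+y'$ and leave $\mathsf g$ invariant. By Lemma \ref{hodo}, $u(t)=\Upsilon(\Psi(\theta^*))$ solves \eqref{NLS}, where
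\[
t=\xi_1(\tau),\qquad\theta_k^*:=\theta_k-\tilde\omega_k\tau-k\xi_2(\tau)-\xi_3(\tau).
\]
Let $\mathtt m^1,\mathtt m^2,\mathtt m^3$ and $\mathsf g^1,\mathsf g^2,\mathsf g^3$ be the components of $\mathtt m$ and $\mathsf g$, and note that $\mathtt m^1$ is close to $1$. Define
\[
\omega_k:=\frac{\tilde\omega_k+k\mathtt m^2+\mathtt m^3}{\mathtt m^1},\qquad\mathsf H(\theta)_k:=\theta_k-\omega_k\mathsf g^1(\theta)+k\mathsf g^2(\theta)+\mathsf g^3(\theta).
\]
Then $\mathsf H(\theta^*)=\theta-\omega t$.

The map $\mathsf H$ is bijective. Indeed, a solution of $\mathsf H(\theta^*)=\theta$ must agree, up to the two symmetries, with $\theta-\tilde\omega\tau$, where $\mathtt m^1\tau+\mathsf g^1(\theta-\tilde\omega\tau)=0$. The left-hand side of this equation has derivative $E^{-2}$, which is close to $1$. So $\tau$ exists and is unique, and it determines $\mathsf g(\theta^*)$ and then $\theta^*$. Since $\TT^\ZZ$ is compact, $\mathsf H$ is a homeomorphism.

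We set $W:=\Psi\circ\mathsf H^{-1}$. Then $(i)$ holds, $(ii)$ follows from \eqref{close}, and $(iii)$ follows from \eqref{nonres}.

The solution is a continuous function of a linear flow on a compact group, so it is almost periodic in every $H^s$. Since $\Upsilon\circ W$ is a homeomorphism onto its image, each $e^{-\ii\omega_kt}$ is a continuous function of $u(t)$. If $u$ were quasi-periodic, all the $\omega_k$ would therefore lie in a finitely generated group. This is impossible, because by $(iii)$ the numbers $\omega_k-k\omega_1+(k-1)\omega_0$, $k\neq0,1$, are rationally independent.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} V.~I. Arnold. Proof of a theorem of A.~N. Kolmogorov on the invariance of quasi-periodic motions under small perturbations of the Hamiltonian. \emph{Russian Math. Surveys} 18, 1963.

\bibitem{BBM} P. Baldi, M. Berti, R. Montalto. KAM for autonomous quasi-linear perturbations of KdV. \emph{Ann. Inst. H. Poincar\'e C} 33, 2016.

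\bibitem{BHM} P. Baldi, E. Haus, R. Montalto. Controllability of quasi-linear Hamiltonian NLS equations. \emph{J. Differential Equations} 264, 2018.

\bibitem{BFG} J. Bernier, E. Faou, B. Gr\'ebert. Rational normal forms and stability of small solutions to nonlinear Schr\"odinger equations. \emph{Ann. PDE} 6, 2020.

\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert. Infinite dimensional invariant tori for nonlinear Schr\"odinger equations. arXiv:2412.11845.

\bibitem{BP} J. Bernier, M. Procesi. Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations. arXiv:2610.26044.

\bibitem{BD} M. Berti, J.-M. Delort. \emph{Almost global solutions of capillary-gravity water waves equations on the circle}. Lecture Notes of the UMI 24, Springer, 2018.

\bibitem{BCGP} L. Biasco, L. Corsi, G. Gentile, M. Procesi. Asymptotically full measure sets of almost-periodic solutions for the NLS equation. arXiv:2412.02648.

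\bibitem{BMP} L. Biasco, J.~E. Massetti, M. Procesi. Almost periodic invariant tori for the NLS on the circle. \emph{Ann. Inst. H. Poincar\'e C} 38, 2021.

\bibitem{Bou} J. Bourgain. On invariant tori of full dimension for 1D periodic NLS. \emph{J. Funct. Anal.} 229, 2005.

\bibitem{Cong} H. Cong. The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation. \emph{Math. Ann.} 390, 2024.

\bibitem{CMP} L. Corsi, R. Montalto, M. Procesi. Almost-periodic response solutions for a forced quasi-linear Airy equation. \emph{J. Dynam. Differential Equations} 33, 2021.

\bibitem{FI} R. Feola, F. Iandoli. Local well-posedness for quasi-linear NLS with large Cauchy data on the circle. \emph{Ann. Inst. H. Poincar\'e C} 36, 2019.

\bibitem{FI2} R. Feola, F. Iandoli. Long time existence for fully nonlinear NLS with small Cauchy data on the circle. \emph{Ann. Sc. Norm. Super. Pisa} 22, 2021.

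\bibitem{FP} R. Feola, M. Procesi. KAM for quasi-linear autonomous NLS. arXiv:1705.07287.

\bibitem{HO} N. Hayashi, T. Ozawa. Remarks on nonlinear Schr\"odinger equations in one space dimension. \emph{Differential Integral Equations} 7, 1994.

\bibitem{Hu} G. Huang. Infinite-dimensional invariant tori for generalized Benjamin--Ono equations on the circle. arXiv:2612.03140.

\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch. Resonant one dimensional nonlinear geometric optics. \emph{J. Funct. Anal.} 114, 1993.

\bibitem{KP} S. Kuksin, J. P\"oschel. Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation. \emph{Ann. of Math.} 143, 1996.

\bibitem{Pos} J. P\"oschel. Small divisors with spatial structure in infinite dimensional Hamiltonian systems. \emph{Comm. Math. Phys.} 127, 1990.

\bibitem{Sim} L. Simon. Isolated singularities of extrema of geometric variational problems. In \emph{Harmonic mappings and minimal immersions}, Lecture Notes in Math. 1161, Springer, 1985.

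\bibitem{WY} Y. Wu, X. Yuan. Infinite-dimensional invariant tori for the perturbed modified KdV equation. arXiv:2611.24652.

\end{thebibliography}
\end{document}
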